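\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\def\CF{{\mathcal{F}}} \def\CG{{\mathcal{G}}} \def\CH{{\mathcal{H}}}
\def\CN{{\mathcal{N}}} \def\CO{{\mathcal{O}}} \def\CR{{\mathcal{R}}}
\def\CZ{{\mathcal{Z}}}
\def\F{{\mathbb{F}}} \def\Z{{\mathbb{Z}}}
\def\fm{{\mathfrak{m}}} \def\fn{{\mathfrak{n}}} \def\fp{{\mathfrak{p}}}
\def\fq{{\mathfrak{q}}} \def\fQ{{\mathfrak{Q}}}
\def\Aut{\mathrm{Aut}} \def\Br{\mathrm{Br}} \def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}} \def\nil{\mathrm{nil}} \def\res{\mathrm{res}}
\def\tr{\mathrm{tr}} \def\Tr{\mathrm{Tr}} \def\ten{\otimes}

\title{On the defect groups of stably equivalent blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
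We show that in odd characteristic a block which is stably equivalent of Morita type
to a block of a symmetric group or of a finite general linear group has the same defect
groups, up to isomorphism. This follows from a result on arbitrary blocks: if $A$ is an
abelian normal subgroup of a defect group $P$, and $P/A$ acts on $\Omega_1(A)$ faithfully
and without transvections, then such equivalences preserve $A$ together with its automiser
in the fusion system. No hypothesis is made on the second block or on the bimodule
inducing the equivalence.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of odd characteristic $p$, and a block is
a block algebra of a finite group over $k$. A block $B$ comes with a defect group $P$ and
a fusion system $\CF$ on $P$, both defined in terms of the ambient group. Linckelmann and
Stancu \cite{LS} motivate their study of graded centers by asking how much of $\CF$ can be
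recovered from the stable module category of $B$. We consider this question for stable
equivalences of Morita type. Morita equivalences and, by \cite{Ri}, derived equivalences
give rise to equivalences of this kind.

Even the recovery of $P$ from the Morita equivalence class of $B$ is a long-standing
problem; see \cite{Sc, NS}. The order, exponent and rank of $P$ are Morita invariants, and
so is its isomorphism class as long as one compares only blocks with abelian defect groups
\cite{Be}. Navarro and Sambale \cite{NS} settled the case $|P|\leq p^3$ and, over a
$p$-adic ring, obtained similar results for metacyclic groups. Puig's theorems
\cite{Pu3} recover both $P$ and $\CF$, but they require a bimodule with endopermutation
source. In characteristic $2$, non-isomorphic $2$-groups can have isomorphic group
algebras \cite{GMR}. Our first result covers two classical families of blocks, whose defect
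groups have unbounded derived length.

\begin{Theorem} \label{classical}
Let $B$ be a block of a symmetric group, or of $GL_n(q)$ for some prime power $q$. Let
$B'$ be a block of an arbitrary finite group. If there is a stable equivalence of Morita
type between $B$ and $B'$, then the defect groups of $B$ and $B'$ are isomorphic.
\end{Theorem}

The general statement behind this is as follows.

\begin{Theorem} \label{main}
Let $B$, $B'$ be blocks which are stably equivalent of Morita type, with defect groups
$P$, $P'$ and fusion systems $\CF$, $\CF'$. Let $A$ be an abelian normal subgroup of $P$
such that
$$|[\Omega_1(A),x]|\geq p^2\qquad\text{for all } x\in P\setminus A.$$

\smallskip\noindent (i)
There are a normal subgroup $A'=C_{P'}(\Omega_1(A'))$ of $P'$ and an isomorphism
$A\cong A'$ which carries $\Aut_\CF(A)$ onto $\Aut_{\CF'}(A')$. In particular
$P/A\cong P'/A'$.

\smallskip\noindent (ii)
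If $H^2(\Aut_\CF(A);A)=0$, then $P\cong P'$ and $N_\CF(A)\cong N_{\CF'}(A')$.

\smallskip\noindent (iii)
If $H^2(\Aut_\CF(A);A)=0$ and $A$ is normal in $\CF$, then $\CF\cong\CF'$.
\end{Theorem}

The cohomological condition holds if some element of $\Aut_\CF(A)$ inverts $A$. It also
holds if $H^2(P/A;A)=0$, and then the hypotheses of (ii) involve $P$ alone. Thus every
finite $p$-group is a retract of one which is determined by the stable equivalence class
of any block having it as a defect group:

\begin{Corollary} \label{wreath}
Let $P$ be the regular wreath product of a nontrivial finite abelian $p$-group by an
arbitrary finite $p$-group. The class of blocks with defect group $P$ is closed under
stable equivalences of Morita type.
\end{Corollary}

Statement (iii) applies, for instance, to the principal block of $S_p\wr S_n$ for all $n$,
and, with $A=P$, to all blocks with abelian defect groups.

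Theorem \ref{main} comes from a statement about a single Brauer pair. We call a Brauer
pair $(E,e)$ {\it elementary} if $E$ is elementary abelian, and {\it maximal elementary}
if it is maximal among the elementary pairs. A {\it transvection} of $E$ is an
automorphism $w$ of order $p$ with $|[E,w]|=p$. If $(E,e)$ is maximal elementary and the
block $kC_G(E)e$ has an abelian defect group $A$, then $E=\Omega_1(A)$, and the action of
$N_G(E,e)/C_G(E)$ on $E$ extends naturally to $A$; see Lemma \ref{localblock}.

\begin{Theorem} \label{local}
Let $B$, $B'$ be blocks of $kG$, $kG'$ which are stably equivalent of Morita type. Let
$(E,e)$ be a maximal elementary $B$-Brauer pair such that $kC_G(E)e$ has an abelian defect
group $A\neq 1$, and set $W=N_G(E,e)/C_G(E)$. There is a maximal elementary $B'$-Brauer
pair $(E',e')$ such that the following hold for a defect group $A'$ of $kC_{G'}(E')e'$ and
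for $W'=N_{G'}(E',e')/C_{G'}(E')$.

\smallskip\noindent (i) We have $A\cong A'$ and $|W|=|W'|$.

\smallskip\noindent (ii) If $W$ contains no transvection of $E$, then some isomorphism
$A\cong A'$ carries $W$ onto $W'$.
\end{Theorem}

Here $W$ may have order divisible by $p$, and it may contain reflections.

The graded center of the stable category can be infinite-dimensional in a single degree
\cite{LS}. We work instead with Hochschild cohomology, which maps to the graded center, is
finitely generated and carries the Gerstenhaber bracket. Its minimal primes come from the
maximal elementary pairs, as in the stratification theorems of Quillen \cite{Qu} and of
Pakianathan and Witherspoon \cite{PW}. We determine the localisations at these primes,
nilpotent elements included. The bracket detects whether the local defect group is
abelian. If it is, we obtain an equivariant isomorphism between $kA$ and $kA'$ whose
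coefficients are algebraic functions on a component of the cohomology variety. The main
step is to show that these functions have no poles, and hence are constant. Recovering a
Weyl group by Galois theory is an idea familiar from Adams and Wilkerson \cite{AW}; their
tool, the Steenrod operations, is not available to us. The classification of finite simple
groups is not used.

These results do not settle the problem for all defect groups. We do not know whether
transvections can be allowed in Theorem \ref{local} (ii), or whether the class of the
extension of $P/A$ by $A$ is always preserved in the situation of Theorem \ref{main}.

\section{Background material}

We refer to \cite{LiBook} for block theory, to \cite{AKO} for fusion systems and to
\cite{Ben} for group cohomology. We write $H^*(G)=H^*(G;k)$, and identify $HH^*(kG)$ with
$H^*(G;kG)$, where $G$ acts by conjugation. For a block $B$ of $kG$ this identifies
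$HH^*(B)$ with $H^*(G;B)$, a finitely generated $H^*(G)$-module. We set
$$R(B)=k\oplus\bigoplus_{n>0}HH^n(B).$$
This is a Gerstenhaber subalgebra of $HH^*(B)$. We use stable equivalences only through
the following known facts.

\begin{Proposition} \label{invariance}
If two blocks $B$, $B'$ are stably equivalent of Morita type, then $R(B)\cong R(B')$ as
Gerstenhaber algebras, and the defect groups of $B$ and $B'$ have the same order.
\end{Proposition}

\begin{proof}
For the first statement see \cite{KLZ} or \cite{Wa}. The Grothendieck group of the stable
category of $B$ is the cokernel of the Cartan matrix, and its exponent is the order of a
defect group.
\end{proof}

The standard symmetrising form of $kG$ defines an operator $\Delta$ of degree $-1$ on
$HH^*(kG)$, the transpose of the Connes operator on Hochschild homology. By \cite{Tr},
\begin{equation} \label{BV}
[x,y]=\pm\Delta(xy)\pm\Delta(x)y\pm x\Delta(y),
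\end{equation}
with signs depending only on the degrees. The operator $\Delta$ respects the decomposition
$HH^*(kG)=\bigoplus_g H^*(C_G(g))$ indexed by the conjugacy classes. If $z\in Z(G)$, then
its component $\Delta_z$ is a derivation of $H^*(G)$ which vanishes on the image of
$H^2(G;\Z)$ and commutes with restriction to subgroups containing $z$; see
\cite[Theorem 1.1]{BKL}.

Let $A$ be an abelian $p$-group. Denote by $\Lambda$ the exterior algebra on $H^1(A)$ and
by $S$ the polynomial subalgebra of $H^*(A)$ generated by the image of $H^2(A;\Z)$. The
degree $2$ part of $S$ is $S_2\cong\Hom(\Omega_1(A),k)$. Compatibly with the action of
$\Aut(A)$ we have
\begin{equation} \label{HHA}
HH^*(kA)=kA\ten\Lambda\ten S.
\end{equation}
By the facts just recalled the bracket is $S$-bilinear. Moreover $HH^1(kA)$ is the space
of derivations of $kA$, and $[\theta,x]=\theta(x)$ for $\theta\in HH^1(kA)$ and $x\in kA$.
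An element $\chi\in H^1(A)$ corresponds to the derivation $a\mapsto\chi(a)a$.

\begin{Lemma} \label{localblock}
Let $B$ be a block of $kG$ and $(E,e)$ a maximal elementary $B$-Brauer pair. Set
$H=C_G(E)$, $b=kHe$ and $W=N_G(E,e)/H$. Let $(C,e_C)$ be a maximal $b$-Brauer pair.

\smallskip\noindent (i)
We have $\Omega_1(C)=E$, the block $b$ is nilpotent, and $HH^*(b)\cong HH^*(kC)$ as
Gerstenhaber algebras.

\smallskip\noindent (ii)
If $C$ is abelian, then $W\cong N_G(C,e_C)/C_G(C)$, so that $W$ acts faithfully on $C$.
The isomorphism in (i) can then be chosen $W$-equivariant.
\end{Lemma}

\begin{proof}
As $E$ is central in $H$, it lies in $C$. An element $x\in C\setminus E$ of order $p$
would give a larger elementary pair with first component $E\langle x\rangle$. Thus
$\Omega_1(C)=E$. If $Q\leq C$, then a $p'$-element of $N_H(Q)$ centralises $\Omega_1(Q)$.
Since $p$ is odd it centralises $Q$, by \cite[Theorem 5.3.10]{Go}. Hence $b$ is nilpotent.
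By Puig's theorem \cite{Pu2}, its source algebras have the form $\End_k(V)\ten kC$, where
$V$ is an indecomposable endopermutation module with vertex $C$. In particular $b$ is a
matrix algebra over $kC$, which proves (i).

Let $C$ be abelian. The Frattini argument gives $N_G(E,e)=HN_G(C,e_C)$, and
$N_H(C,e_C)=C_G(C)$ because $b$ is nilpotent. The Brauer homomorphism gives a
$W$-equivariant algebra homomorphism
$$Z(b)\longrightarrow Z(kC_G(C)e_C)=kCe_C\cong kC.$$
It is injective, since the center $1\ten kC$ of the source algebra embeds in its Brauer
quotient at $C$. Hence it is bijective. Finally $b$ is a matrix algebra over the local
ring $Z(b)$, so an automorphism of $b$ which fixes $Z(b)$ elementwise is inner. The Morita
isomorphism $HH^*(b)\cong HH^*(Z(b))$ is therefore equivariant.
\end{proof}

A {\it graded field} is a nonzero commutative $\Z$-graded ring whose nonzero homogeneous
elements are invertible. It is a field or a Laurent polynomial ring over a field, and its
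graded modules are free. Suppose that a finite group $W$ acts faithfully on a graded field
$K$, preserving degrees. For $w\neq 1$ some difference $w(x)-x$ is a unit. Thus $K$ is a
Galois extension of the ring $F=K^W$, and so it is \'etale over $F$, it contains an element
of trace $1$, and
\begin{equation} \label{descent}
X=K\ten_F X^W
\end{equation}
for every $K$-module $X$ with a semilinear action of $W$; see \cite{CHR}.

\section{On the Brauer homomorphism in Hochschild cohomology} \label{brauer}

Let $G$ be a finite group and $E$ an elementary abelian $p$-subgroup. We denote by $\Br_E$
the projection of $kG$ onto $kC_G(E)$ along the span of $G\setminus C_G(E)$, as well as
the maps it induces in cohomology. Let $\lambda\in H^*(E)$ be the product of the
Bocksteins of all nonzero homomorphisms $E\to\F_p$. It is a non zero divisor, it is fixed
by $\Aut(E)$, and it restricts to zero on every proper subgroup. For
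$E\leq X\leq C_G(E)$ let $f_X\in H^*(X)$ be the Evens norm of $\lambda$.

\begin{Lemma} \label{Br}
Let $E\leq X\leq C_G(E)$.

\smallskip\noindent (i)
Multiplication by $f_X$ is injective on $H^*(X;kC_G(E))$ and zero on the kernel of
$\Br_E:H^*(X;kG)\to H^*(X;kC_G(E))$.

\smallskip\noindent (ii)
This map $\Br_E$ is an algebra homomorphism. It annihilates the transfers from all
subgroups of $X$ which do not contain $E$.

\smallskip\noindent (iii)
The map $\Br_E\circ\res^G_{C_G(E)}:HH^*(kG)\to HH^*(kC_G(E))$ is a homomorphism of
Gerstenhaber algebras.
\end{Lemma}

\begin{proof}
Let $Y\leq X$ and $f=\res^X_Y(f_X)$. The Mackey formula for the norm shows that $f=0$ if
$E\not\leq Y$, and that $f$ restricts on $E$ to a power $\lambda^n$ if $E\leq Y$. In the
second case we argue as Broto and Henn \cite{BH} do. Multiplication $E\times Y\to Y$
induces an injective algebra homomorphism $H^*(Y)\to H^*(E)\ten H^*(Y)$. It sends $f$ to
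$\lambda^n\ten 1$ plus terms of positive degree in the second factor. Such an element is a
non zero divisor, and hence so is $f$. Now $H^*(X;kG)$ is the sum of the modules
$H^*(C_X(g))$, with $g$ running over representatives of the $X$-classes in $G$, and
$E\leq C_X(g)$ exactly when $g\in C_G(E)$. This proves (i).

By (i), both $\Br_E(xy)-\Br_E(x)\Br_E(y)$ and, for $E\not\leq Y$, the element
$\Br_E(\tr_Y^X(y))$ are annihilated by $f_X$. They are therefore zero, whence (ii). The
map in (iii) is the transpose of the map on Hochschild homology induced by
$kC_G(E)\subseteq kG$. It thus commutes with $\Delta$, and (iii) follows from (ii) and
\eqref{BV}.
\end{proof}

Let $B$ be a block of $kG$ and $(E,e)$ an elementary $B$-Brauer pair. For
$\zeta\in HH^*(B)$, the element $e\,\Br_E(\res^G_E\zeta)$ is fixed by $C_G(E)$, so it lies
in $H^*(E)\ten Z(kC_G(E)e)$. Factoring out nilpotent elements gives an algebra
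homomorphism to a polynomial ring,
$$r_{E,e}:HH^*(B)\longrightarrow H^*(E)/\nil.$$
The next lemma is the part of the stratification in \cite{PW} that we need.

\begin{Lemma} \label{nil}
A homogeneous element $\zeta\in HH^*(B)$ is nilpotent if $r_{E,e}(\zeta)=0$ for all
maximal elementary $B$-Brauer pairs $(E,e)$.
\end{Lemma}

\begin{proof}
If $(E_1,e_1)\leq(E,e)$, then $z\mapsto e\,\Br_E(z)$ is a unital homomorphism between the
local algebras $Z(kC_G(E_1)e_1)$ and $Z(kC_G(E)e)$. Since $\Br_E$ commutes with
restriction to $E_1$, it follows that $r_{E_1,e_1}=\res^E_{E_1}\circ r_{E,e}$. Thus the
hypothesis holds for all elementary pairs, and $\Br_E(\res^G_E\zeta)$ is nilpotent for
every elementary abelian $p$-subgroup $E$ of $G$.

We show by induction on $|E|$ that $\res^G_E\zeta$ is nilpotent. Some power $y$ of this
element restricts to zero on all proper subgroups of $E$ and satisfies $\Br_E(y)=0$. The
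latter means that $y$ is a sum of transfers from proper subgroups, so $y^2=0$. Finally,
nilpotence in $H^*(G;kG)$ is detected by restriction to the elementary abelian
$p$-subgroups, by Siegel's appendix to \cite{PW}.
\end{proof}

For the rest of this section $(E,e)$ is maximal elementary, $E\neq 1$, and $H$, $b$, $W$
are as in Lemma \ref{localblock}. We set $\CH=HH^*(b)$ and write $\Tr(x)=\sum_{w\in W}w(x)$
for $x\in\CH$. By Lemma \ref{Br} we have a homomorphism of Gerstenhaber algebras
$$\beta=e\,\Br_E\circ\res^G_H:HH^*(kG)\longrightarrow\CH^W.$$
It sends the unit element $1_B$ of $B$ to $e$. In the other direction, the inclusion
$b\subseteq kG$ allows us to define $\tau(x)=1_B\,\tr_H^G(x)\in HH^*(B)$ for $x\in\CH$.

\begin{Lemma} \label{trace}
We have $\beta(\tau(x))=\Tr(x)$ for all $x\in\CH$.
\end{Lemma}

\begin{proof}
By the Mackey formula, $\beta(\tau(x))$ is the sum over the double cosets $HgH$ of the
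elements $e\,\tr_Y^H\Br_E(\res_Y({}^gx))$, where $Y=H\cap{}^gH$. By Lemma \ref{Br} (ii)
such a term vanishes unless $E\leq Y$. Suppose that $E\leq Y$. Then $\Br_E$ is
multiplicative on $H^*(Y;kG)$, and ${}^gx={}^ge\cdot{}^gx$, so the term vanishes unless
$\Br_E({}^ge)\neq 0$. In that case $E$ lies in a defect group of ${}^gb$, and Lemma
\ref{localblock} (i) gives $E={}^gE$. The term is then $e\cdot{}^gx$. This is ${}^gx$ if
$g\in N_G(E,e)$, and zero otherwise.
\end{proof}

The only maximal elementary $b$-Brauer pair is $(E,e)$. By Lemma \ref{nil}, applied to
$b$, the ring $\CH/\nil$ embeds in $H^*(E)/\nil$, so it is a domain. The non-nilpotent
homogeneous elements of $\CH$ have even degree and hence are central. Let $\CH_\circ$ be
obtained by inverting them. Its nilradical $\fm$ is nilpotent, and $\CH_\circ/\fm$ is a
graded field.

The group $W$ acts faithfully on $\CH/\nil$. Indeed, if $u\in H^2(E)$, then the Evens norm
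of $1+u$ restricts on $E$ to $(1+u)^{|H:E|}$. One homogeneous component of this is a
nonzero multiple of $u^{p^a}$, where $p^a$ is the $p$-part of $|H:E|$.

Let $\fp_{E,e}$ be the kernel of $r_{E,e}$ on $R(B)$. Let $\CR$ be obtained from $R(B)$ by
inverting the homogeneous elements outside $\fp_{E,e}$. The brackets extend uniquely to
$\CR$ and $\CH_\circ$ by the Leibniz rule.

\begin{Proposition} \label{generic}
The map $\beta$ induces an isomorphism of Gerstenhaber algebras $\CR\cong\CH_\circ^W$. The
minimal homogeneous primes of $R(B)$ are exactly the ideals $\fp_{E,e}$, with $(E,e)$
maximal elementary.
\end{Proposition}

\begin{proof}
As $W$ acts faithfully on the domain $\CH/\nil$, there is a homogeneous $y\in\CH$ such that
$\Tr(y)$ is not nilpotent. The element $f=f_He$ is $W$-invariant and not nilpotent.
Multiplying by $f$, we may assume that $y$ has positive degree.

A homogeneous element of $\CH_\circ^W$ can be written as $x/s$ with $s\in\CH^W$. It is
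then equal to $\Tr(xy)/\Tr(sy)$, so it lies in the image of $\CR$ by Lemma \ref{trace}.
Next suppose that $\zeta\in R(B)$ satisfies $\beta(\zeta)s=0$, where $s$ is homogeneous and
not nilpotent. We may take $s$ to be $W$-invariant. By Lemma \ref{Br} (i),
$$\zeta\cdot\tau(fsy)=\tr_H^G(\res^G_H(\zeta)\,fsy)=\tr_H^G(\beta(\zeta)\,fsy)=0.$$
Since $\beta(\tau(fsy))=fs\Tr(y)$ is not nilpotent, $\zeta$ becomes zero in $\CR$. This
proves the first statement. In particular the homogeneous elements of $\fp_{E,e}$ become
nilpotent in $\CR$, so this prime is minimal. By Lemma \ref{nil} every homogeneous prime
contains one of the finitely many ideals $\fp_{E,e}$.
\end{proof}

We identify $\CR$ with $\CH_\circ^W$. Fix a power $\nu>1$ of $p$ with $\fm^\nu=0$. Denote
by $K$ and $F$ the rings of $\nu$-th powers of the even parts of $\CH_\circ$ and $\CR$,
respectively. Taking $\nu$-th powers gives an isomorphism $\CH_\circ/\fm\cong K$, so $K$ is
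a graded field on which $W$ acts faithfully. As there is an element of trace $1$, the map
$\CR\to(\CH_\circ/\fm)^W$ is onto, and so $F=K^W$. The bracket is $K$-bilinear because
$p$ divides $\nu$. From \eqref{descent} we get
\begin{equation} \label{basechange}
\CH_\circ=K\ten_F\CR,\qquad \fm=K\ten_F\fm^W.
\end{equation}

\section{On group algebras of abelian $p$-groups}

For a Gerstenhaber algebra $\CG$ with nilradical $\fm$ we set
$$\fn(\CG)=\{x\in\fm\mid [x,\CG]\subseteq\fm\}.$$
This is an ideal containing $\fm^2$. We call $\CG$ {\it nondegenerate} if
$\fn(\CG)=\fm^2$.

\begin{Lemma} \label{nondeg}
Let $C\neq 1$ be a finite $p$-group with $\Omega_1(C)\leq Z(C)$, and let $\CH=HH^*(kC)$.
Then $\CH_\circ$ is nondegenerate if and only if $C$ is abelian.
\end{Lemma}

\begin{proof}
Let $C$ be abelian with basis $a_1,\dots,a_r$, and let $\chi_1,\dots,\chi_r$ be the dual
basis of $H^1(C)$. By \eqref{HHA} we have $\CH_\circ=kC\ten\Lambda\ten S_\circ$, where
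$S_\circ$ is the graded field of fractions of $S$. The elements $a_i-1$ and $\chi_i$ form
an $S_\circ$-basis of $\fm/\fm^2$. We have $[\chi_i,a_j]=\delta_{ij}a_j$ and
$[\chi_i,\chi_j]=[a_i,a_j]=0$. Thus $\CH_\circ$ is nondegenerate.

In general write $\CH=\CZ\oplus\CN$, where $\CZ=H^*(C;kZ(C))$ and $\CN$ is the sum of the
components indexed by the noncentral classes. Set $E=\Omega_1(C)$. By Lemma \ref{nil} the
nilradical of $\CH$ is the kernel of $r=r_{E,1}$. Noncentral class sums have augmentation
zero, so $r(\CN)=0$.

Let $x\in\CN$ and $y\in\CH$ be homogeneous. Since $\Delta(\CN)\subseteq\CN$, formula
\eqref{BV} gives $r([x,y])=\pm r(\Delta(xy))$. The element $x$ is a sum of transfers from
proper subgroups containing $Z(C)$. Hence so is $xy$, and so is the component of $xy$ in
$H^*(C)$ indexed by any $z\in Z(C)$. By the Mackey formula this component restricts to zero
on $Z(C)$. The same then holds for its image under $\Delta_z$. Thus $r([x,y])=0$.

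Every element of $\CH$ is congruent modulo nilpotent elements to an element of $H^*(C)$.
Hence $\CH_\circ$ is obtained by inverting the non-nilpotent homogeneous elements of
$H^*(C)$, and $\CH_\circ=\CZ_\circ\oplus\CN_\circ$. We have shown that
$\CN_\circ\subseteq\fn(\CH_\circ)$. If $\CH_\circ$ is nondegenerate, it follows that
$\fm=(\fm\cap\CZ_\circ)+\fm^2$. As $\fm$ is nilpotent and $\CZ_\circ$ is a subalgebra, we
get $\fm\subseteq\CZ_\circ$, so $\CN_\circ=0$. But a non-nilpotent element of $H^*(C)$ has
nonzero restriction to $E$, and hence to every $C_C(g)$. No class sum therefore becomes
zero in $\CH_\circ$. Thus $C$ has no noncentral class.
\end{proof}

We shall also need to pass from group algebras to groups in the presence of a group action
of order divisible by $p$.

\begin{Proposition} \label{modules}
Let $W$ be a finite group acting on finite abelian $p$-groups $A$ and $A'$. If there is a
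$W$-equivariant $k$-algebra isomorphism $\varphi:kA\to kA'$, then $A\cong A'$ as
$\Z W$-modules.
\end{Proposition}

\begin{proof}
We use induction on $|A|$, and may assume that $A\neq 1$. The two groups have the same
exponent $p^n$. We first show that they have a nonzero direct summand in common.

Let $\CO$ be the ring of Witt vectors of $k$. Let $d:\CO A\to\CO A\ten_\Z A$ be the
$\CO$-linear derivation with $d(a)=a\ten a$ for $a\in A$. We regard the elements of its
target as linear combinations of the elements of $A$ with coefficients in $\CO\ten A$.
For $u\in(kA)^\times$ choose a lift $\tilde u\in\CO A$, and let $\rho(u)\in\CO\ten A$ be
the coefficient of $1$ in $\tilde u^{-1}d\tilde u$. Since $p$ is odd, any other lift is of
the form $\tilde u\exp(v)$ with $v\in p\CO A$. This changes $\tilde u^{-1}d\tilde u$ by
$dv$, in which the coefficient of $1$ is zero. Thus
$$\rho:(kA)^\times\longrightarrow\CO\ten A$$
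is a well-defined $W$-equivariant group homomorphism.

Let $\bar A$ be the quotient of $A$ by the elements of order dividing $p^{n-1}$. Denote by
$\bar\rho(u)$ the image of $\rho(u)$ in $k\ten\bar A$, and by $\ell(u)$ the image in
$k\ten\bar A$ of the sum of all coefficients of $u^{-1}du$. We claim that
\begin{equation} \label{cartier}
\bar\rho=(\sigma\ten 1)\circ\ell,\qquad\text{where }\sigma(c)=c^{p^n}\text{ for }c\in k.
\end{equation}
The elements $1-ca$, with $a\in A$ and $1\neq c\in k$, generate $(kA)^\times$. Indeed, the
map $(c_a)_{a\in A}\mapsto\prod_a(1-c_aa)$ has bijective differential at $0$, so its image
contains a dense open subset of the connected group $(kA)^\times$. It therefore suffices to
check \eqref{cartier} on $u=1-ca$. Here $u^{-1}du=-ca(1-ca)^{-1}\ten a$. If $a$ has order
less than $p^n$, both sides vanish. Otherwise the coefficient of $1$ in $-ca(1-ca)^{-1}$
is $-c^{p^n}/(1-c^{p^n})$, and the sum of its coefficients is $-c/(1-c)$. This proves the
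claim.

Let $J$ be the radical of $kA$. The map $x\mapsto\ell(1+x)$ identifies $k\ten\bar A$ with
the quotient of $J$ by $J^2+\{x\mid x^{p^{n-1}}=0\}$, and $\varphi$ induces an isomorphism
between this quotient and its analogue for $A'$. Let $\alpha:\CO\ten A'\to\CO\ten A$ be
the $\CO W$-homomorphism extending $a'\mapsto\rho(\varphi^{-1}(a'))$. By \eqref{cartier},
the matrix of the induced map $k\ten\bar A'\to k\ten\bar A$ is the image under $\sigma$ of
an invertible matrix. The same holds for the map $\alpha':\CO\ten A\to\CO\ten A'$ defined
using $\varphi$. Hence $\alpha\alpha'$ is not nilpotent. Now $\alpha$ and $\alpha'$ are
$\CO$-linear combinations of $\Z W$-homomorphisms. If $A$ and $A'$ had no common
indecomposable summand, then $\alpha\alpha'$ would lie in the nilpotent ideal
$\CO\ten J(\End_{\Z W}(A))$. Thus $A\cong A_1\times A_2$ and $A'\cong A_1\times A_2'$ as
$\Z W$-modules, with $A_1\neq 1$.

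We cancel $A_1$ by Lov\'asz's counting argument \cite{Lo}. By the Nullstellensatz there is
an equivariant isomorphism $\F A\cong\F A'$ over some finite subfield $\F$ of $k$. For a
finite commutative $\F$-algebra $X$ with an action of $W$, let $h(A,X)$ be the number of
equivariant algebra homomorphisms $\F A\to X$. Then
$$h(A_1,X)\,h(A_2,X)=h(A,X)=h(A',X)=h(A_1,X)\,h(A_2',X).$$
The augmentation shows that $h(A_1,X)\neq 0$, so $h(A_2,X)=h(A_2',X)$ for all $X$. Sort
the homomorphisms by their images. Induction on $|X|$ shows that the numbers of surjective
ones agree as well. For $X=\F A_2'$ we obtain an equivariant isomorphism
$\F A_2\cong\F A_2'$. By induction $A_2\cong A_2'$ as $\Z W$-modules.
\end{proof}

\section{Proof of Theorem \ref{local}}

Using Proposition \ref{invariance}, we identify $R(B)$ and $R(B')$ and denote this algebra
by $R$. By Proposition \ref{generic} there is a maximal elementary $B'$-Brauer pair
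$(E',e')$ with $\fp_{E,e}=\fp_{E',e'}$. We keep the notation of Section \ref{brauer}, use
primes for the objects attached to $(E',e')$, and choose the same $\nu$ on both sides.
Then
$$\CH_\circ^W=\CR=(\CH'_\circ)^{W'}.$$

By Lemmas \ref{localblock} and \ref{nondeg}, $\CH_\circ$ is nondegenerate. By
\eqref{basechange} we have $\fn(\CH_\circ)=K\ten_F\fn(\CR)$, and likewise for $\CH'_\circ$.
Hence $\CR$ and $\CH'_\circ$ are nondegenerate, and Lemma \ref{nondeg} shows that $A'$ is
abelian. By Lemma \ref{localblock} (ii) we may now write, equivariantly,
$$\CH=kA\ten\Lambda\ten S,\qquad\CH'=kA'\ten\Lambda'\ten S'.$$
The quotient of $\CH_\circ$ by the ideal generated by the odd elements is
$kA\ten S_\circ$. Consider the ranks over $S_\circ$ of the successive quotients of the
powers of its nilradical. Their generating polynomial is
$\prod_i(1+t+\dots+t^{q_i-1})$, where the $q_i$ are the orders of the cyclic factors of
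$A$. This polynomial determines $A$, and by \eqref{basechange} it can be computed from
$\CR$. Thus $A\cong A'$.

The algebra $\CH$ is finite over $H^*(G)$, so $S$ is finite over $R/\fp_{E,e}$. It follows
that $S^W$ is the integral closure of $R/\fp_{E,e}$ in $\CR/\nil=S_\circ^W$. Hence
$S^W\cong(S')^{W'}$ as graded algebras. The quotient of the Hilbert series of $S$ by that
of $S^W$ takes the value $|W|$ at $1$. Since $S$ and $S'$ have the same Hilbert series,
$|W|=|W'|$. This proves (i).

From now on $W$ contains no transvection. If $A$ is cyclic, then $\Aut(A)$ is cyclic and
(ii) follows from (i). We therefore assume that $A$ has rank $r\geq 2$.

The ring $K\ten_FK'$ is finite and \'etale over both $K$ and $K'$, so it is a finite
product of graded fields. Each of $W$ and $W'$ permutes the factors transitively, because
the fixed rings $K'$ and $K$ are domains. Let $L$ be one of the factors. Its stabiliser
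$\Gamma$ in $W\times W'$ projects onto $W$ and onto $W'$. The ring $M=L\ten_KS_\circ$ is
\'etale over $S_\circ$, hence reduced, and its $\nu$-th powers lie in $L$. So $M$ is a
graded field, and so is $M'=L\ten_{K'}S'_\circ$. By \eqref{basechange} we obtain a
$\Gamma$-equivariant isomorphism of Gerstenhaber algebras
$$\Phi:\ kA\ten\Lambda\ten M\ \cong\ L\ten_F\CR\ \cong\ kA'\ten\Lambda'\ten M'.$$
Here $\Gamma$ acts on $kA$ through $W$ and on $kA'$ through $W'$. We identify $M$ with $M'$
by the isomorphism which $\Phi$ induces modulo the nilradicals. The brackets on both sides
are $M$-bilinear. The map $\Phi$ need not be $M$-linear, but $\Phi(c)-c$ is nilpotent for
$c\in M$, and therefore $\Phi(c^\nu)=c^\nu$. Since $\Phi\circ\beta=\beta'$ on $R$, Lemma
\ref{trace} gives
\begin{equation} \label{traces}
\Phi(\Tr(x))\in\CH'\quad\text{for all homogeneous $x\in\CH$ of positive degree.}
\end{equation}
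Factoring out the ideals generated by the odd elements, we get an isomorphism
$$\varphi:kA\ten M\longrightarrow kA'\ten M.$$
Our aim is to show that $\varphi(kA)=kA'$.

Let $T$ be the integral closure in $M$ of the image of $R$. This is a normal graded domain
which contains $S$ and $S'$ and is finite over each of them. Its degree zero part is $k$.
For a homogeneous prime $\fQ$ of height one in $T$, let $U_\fQ\subseteq M$ be obtained from
$T$ by inverting the homogeneous elements outside $\fQ$. The poles of a homogeneous element
of $M$ are homogeneous primes. Thus
\begin{equation} \label{constant}
\text{an element of degree zero which lies in every $U_\fQ$ belongs to $k$.}
\end{equation}
Fix $\fQ$, and write $U=U_\fQ$. The prime $\fq=\fQ\cap S$ has height one, so
$\fq\cap S_2$ has dimension at most one. Set
$$I=\{w\in W\mid (w-1)S_2\subseteq\fq\}.$$
This is a subgroup of $W$. Since $S_2\cong\Hom(E,k)$, a nontrivial element of $I$ with
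determinant $1$ would be a transvection of $E$. Hence the determinant embeds $I$ in
$\F_p^\times$, and $I$ is cyclic of order $m$ dividing $p-1$.

\begin{Lemma} \label{inertia}
We have $\Phi(\CH^I)\subseteq kA'\ten\Lambda'\ten U$.
\end{Lemma}

\begin{proof}
Choose $s_0\in S_2\setminus\fq$, which is possible as $r\geq 2$. For each
$w\in W\setminus I$ choose $s_w\in S_2$ with $s_w-w(s_w)\notin\fq$. For $v\in W$ set
$$\pi(v)=v(s_0)\prod_{w\in W\setminus I}\bigl(v(s_w)-w(s_w)\bigr).$$
Then $\pi(v)=0$ for $v\notin I$. For $v\in I$ we have $\pi(v)\equiv\pi(1)\not\equiv 0$
modulo $\fq$. As $m$ is prime to $p$, the homogeneous element $c=\sum_{v\in I}\pi(v)$ does
not lie in $\fq$. Expanding the product, we can write $\pi(v)=\sum_jc_j\,v(d_j)$. Here
$c_j,d_j\in S$ are homogeneous and independent of $v$, and the $d_j$ have positive degree.
For $x\in\CH^I$ we get
$$c^\nu x=\sum_{v\in W}\pi(v)^\nu v(x)=\sum_jc_j^\nu\,\Tr(d_j^\nu x).$$
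Now apply $\Phi$. By \eqref{traces}, $c^\nu\Phi(x)$ lies in $kA'\ten\Lambda'\ten T$, and
$c$ is a unit in $U$.
\end{proof}

If $m=1$, this already shows that $\varphi(kA)\subseteq kA'\ten U$. Suppose that $m>1$.
Then $A=[A,I]\times C_A(I)$, and $[A,I]$ is cyclic because $[E,I]$ has order $p$. We can
therefore write
$$kA=k[t_1,\dots,t_r]/(t_1^{q_1},\dots,t_r^{q_r}),$$
where $t_1$ is an eigenvector for $I$ and $t_2,\dots,t_r$ are fixed by $I$. Set
$y_i=\varphi(t_i)$. The elements $t_1^m,t_2,\dots,t_r$ and the derivation
$\theta=t_1\,\partial/\partial t_1\in HH^1(kA)$ belong to $\CH^I$. By Lemma \ref{inertia},
\begin{equation} \label{integral}
y_1^m,y_2,\dots,y_r\in kA'\ten U,\qquad\Phi(\theta)\in kA'\ten\Lambda'\ten U.
\end{equation}
It remains to deal with $y_1$. We begin with the linear terms. Denote by $J$, $J'$ the
radicals of $kA$, $kA'$.

\begin{Lemma} \label{linear}
The map $J/J^2\to(J'/J'^2)\ten M$ induced by $\varphi$ is an isomorphism onto $J'/J'^2$.
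\end{Lemma}

\begin{proof}
The map induced by $\varphi$ on $(J/J^2)\ten M$ is an $M$-linear isomorphism of degree zero.
By \eqref{constant} it suffices to show that its matrix entries lie in $U$, for each $\fQ$.
This is clear if $m=1$. Let $m>1$. By \eqref{integral} only the image of $t_1$ is in
question. Write it as $\sum_jg_j(a_j'-1)$, where the $a_j'$ form a basis of $A'$ and
$g_j\in M$. Since $m<p$, the space $J'^m/J'^{m+1}$ is the $m$-th symmetric power of
$J'/J'^2$. The coefficient of $(a_j'-1)^m$ in the image of $y_1^m$ is $g_j^m$. Thus
$g_j^m\in U$, and $g_j\in U$ because $U$ is normal.
\end{proof}

\begin{Lemma} \label{nopoles}
We have $\varphi(kA)=kA'$.
\end{Lemma}

\begin{proof}
By \eqref{constant} and the equality $|A|=|A'|$, it suffices to show that
$y_1\in kA'\ten U$ whenever $m>1$.

Bracketing with $\Phi(\theta)$ induces an $M$-linear derivation $D$ of $kA'\ten M$ with
$D\circ\varphi=\varphi\circ\theta$. By \eqref{integral}, $D$ preserves $kA'\ten U$. From
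the corresponding properties of $\theta$ we see that $D^p=D$, that $D$ preserves
$J'\ten M$, that $D(y_i)=0$ for $i\geq 2$, and that the eigenspace of $D$ for the
eigenvalue $1$ is $y_1\ker(D)$.

By Lemma \ref{linear}, some element of $J'$ is congruent to $y_1$ modulo $J'^2\ten M$. Let
$y$ be its component in the eigenspace for $1$. The projection onto this eigenspace is a
polynomial in $D$ over $\F_p$. Hence $y\in J'\ten U$, and $y$ is still congruent to $y_1$
modulo $J'^2\ten M$. It follows that
$$y_1=yh\qquad\text{for some } h\in\ker(D)\cap(1+J'\ten M).$$
In particular $y^{q_1}=0$. By Lemma \ref{linear} and \eqref{integral}, the elements
$y,y_2,\dots,y_r$ generate $kA'\ten U$ as a $U$-algebra. The monomials
$$y^{n_1}y_2^{n_2}\cdots y_r^{n_r}\qquad(0\leq n_i<q_i)$$
therefore span $kA'\ten U$. There are $|A'|$ of them, so they form a $U$-basis.

The kernel of $D$ is the $M$-span of those monomials for which $p$ divides $n_1$. Since
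$m<p$, multiplication by $y^m$ sends these to distinct members of the basis. Now
$h^m\in\ker(D)$, and $y^mh^m=y_1^m$ lies in $kA'\ten U$. Hence $h^m\in kA'\ten U$. The
unit $h$ has $p$-power order, so it is a power of $h^m$. Thus $h$ lies in $kA'\ten U$, and
so does $y_1=yh$.
\end{proof}

We have obtained a $\Gamma$-equivariant algebra isomorphism $kA\cong kA'$. The groups $W$
and $W'$ act faithfully on $kA$ and $kA'$, so $\Gamma$ is the graph of an isomorphism
$W\cong W'$. Proposition \ref{modules} now yields a $\Gamma$-equivariant group isomorphism
$A\cong A'$. This completes the proof of Theorem \ref{local}.

\section{Proof of Theorem \ref{main} and Corollary \ref{wreath}} \label{proofmain}

If $A=1$ then $P=1$, and $P'=1$ by Proposition \ref{invariance}. Let $A\neq 1$ and set
$E=\Omega_1(A)$. The hypothesis implies that $C_P(E)=A$. Let $(E,e)$ be the Brauer pair
contained in the maximal pair which defines $\CF$. As $E$ is normal in $P$, it is fully
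normalised. Hence $A$ is a defect group of $kC_G(E)e$, and $P/A$ is a Sylow $p$-subgroup of
$W=\Aut_\CF(E)$. The first fact shows that $(E,e)$ is maximal elementary. The second shows
that $W$ contains no transvection. By Lemma \ref{localblock} we may identify $W$ with
$\Aut_\CF(A)$.

Let $(E',e')$ be given by Theorem \ref{local}. After conjugation we may assume that it is
contained in the maximal pair which defines $\CF'$, and that $E'$ is fully normalised.
Then we can take $A'=C_{P'}(E')$, and $N_{P'}(E')/A'$ is a Sylow $p$-subgroup of
$W'=\Aut_{\CF'}(A')$. Therefore
\begin{equation} \label{order}
|N_{P'}(E')|=|A'|\,|W'|_p=|A|\,|W|_p=|P|=|P'|.
\end{equation}
So $E'$ and $A'$ are normal in $P'$, and (i) follows from Theorem \ref{local} (ii).

The subgroup $A$ is normal and centric in $N_\CF(A)$. By the model theorem
\cite[Theorem III.5.10]{AKO}, $N_\CF(A)$ is the fusion system of a finite group which has
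$P$ as a Sylow $p$-subgroup and is an extension of $W$ by the module $A$. The same holds
for $N_{\CF'}(A')$. If $H^2(W;A)=0$, then by (i) both groups are isomorphic to
$A\rtimes W$. This proves (ii).

For (iii) we use two further results. Write $H^*(\CF)$ for the algebra of $\CF$-stable
elements in $H^*(P)$. By a theorem of Linckelmann \cite{LiHH}, the graded algebras
$H^*(\CF)/\nil$ and $HH^*(B)/\nil$ are isomorphic. By a theorem of Benson, Grodal and
Henke \cite{BGH}, in the form given by Todea \cite{To}, two saturated fusion systems
$\CF_0\subseteq\CF_1$ on the same $p$-group of odd order are equal if every element of
$H^*(\CF_0)$ has a $p^a$-th power in $H^*(\CF_1)$ for some $a$.

Set $\CF_0=N_{\CF'}(A')$. Under the hypotheses of (iii) we have $\CF_0\cong\CF$, by (ii).
Hence
$$H^*(\CF_0)/\nil\ \cong\ R(B)/\nil\ \cong\ R(B')/\nil\ \cong\ H^*(\CF')/\nil.$$
The inclusion $H^*(\CF')\subseteq H^*(\CF_0)$ remains injective modulo nilpotent elements.
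Comparing dimensions in each degree, we see that it becomes bijective. Thus $\CF_0=\CF'$,
which proves (iii).

For Corollary \ref{wreath}, let $A$ be the base group of $P$. An element $x$ outside $A$
permutes the direct factors of $A$ with an orbit of length at least $p$. So
$[\Omega_1(A),x]$ has rank at least $p-1\geq 2$. Restriction embeds $H^2(\Aut_\CF(A);A)$ in
$H^2(P/A;A)$, which is zero by Shapiro's lemma. Thus Theorem \ref{main} (ii) applies.

\section{Proof of Theorem \ref{classical}}

We may assume that $B$ has a defect group $P\neq 1$. Suppose first that $B$ is a block of a
symmetric group, or of $GL_n(q)$ with $q$ prime to $p$. In the first case the fusion system
of $B$ is that of a symmetric group $S_{pw}$, by Puig \cite{Pu1}. In the second case it is
that of a direct product of general linear groups over finite extensions of $\F_q$, by
Brou\'e \cite{Br}; see also \cite[\S 7]{Ke} for both results. By the usual description of
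the Sylow subgroups of these groups, $P=A\rtimes Q$ with
$$A=\prod_i(C_{p^{a_i}})^{w_i},\qquad W=\Aut_\CF(A)=\prod_iC_{d_i}\wr S_{w_i}.$$
Here $d_i$ divides $p-1$, the group $C_{d_i}$ acts faithfully on $C_{p^{a_i}}$, and $Q$ is
a Sylow $p$-subgroup of $\prod_iS_{w_i}$. A nontrivial element of $Q$ has a cycle of length
at least $p$, so $A$ satisfies the hypothesis of Theorem \ref{main}.

The $i$-th factor of $A$ is induced from the module $C_{p^{a_i}}$ for a subgroup
$C_{d_i}\times W_i$ of $W$. Here $W_i$ acts trivially, and it is a product of the same form
as $W$, with $w_i$ replaced by $w_i-1$. By Shapiro's lemma,
$$H^2(W;A)=\bigoplus_iH^2(C_{d_i}\times W_i;C_{p^{a_i}}).$$
A summand with $d_i>1$ vanishes, since the normal $p'$-subgroup $C_{d_i}$ has no nontrivial
fixed point. Let $d_i=1$. Modulo a normal $p'$-subgroup, $W_i$ is a product of symmetric
groups, and the abelianisation and Schur multiplier of such a product are $2$-groups. So
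this summand vanishes too. Theorem \ref{main} (ii) now gives the result.

Suppose next that $G=GL_n(q)$ with $q$ a power of $p$. Then $n\geq 2$, and $P$ is a Sylow
$p$-subgroup of $G$ by \cite{Hu}. Take $P$ to be the upper unitriangular group. Set
$m=\lfloor n/2\rfloor$, and let $A$ be the unipotent radical of the standard parabolic
subgroup of type $(m,n-m)$. This is an elementary abelian normal subgroup of $P$, with
$C_G(A)=Z(G)\times A$. All blocks of $kC_G(A)$ are thus stable under $N_G(A)$, and
$$W=\Aut_\CF(A)=(GL_m(q)\times GL_{n-m}(q))/Z(G)$$
acts on $A$ as on a tensor product of spaces of dimensions $m$ and $n-m$. The central
element of $W$ given by $(-1,1)$ inverts $A$, so $H^2(W;A)=0$.

For $x\in P\setminus A$ the group $[A,x]$ is a nonzero $\F_q$-subspace of $A$. If
$n\geq 4$ it has dimension at least $2$. Indeed, $x$ acts nontrivially on one tensor
factor, and an $x$-stable flag in the other factor filters $A$ by at least two copies of
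the first. If $n=2$ then $P=A$. Theorem \ref{main} (ii) therefore applies unless $n=3$ and
$q=p$.

In this last case $|P|=p^3$, $A\cong C_p\times C_p$ and $W=GL_2(p)$. Theorem \ref{local} (i)
gives $A'\cong A$ and $|W'|=|GL_2(p)|$, so $W'=\Aut(A')$. By \eqref{order}, which uses only
these equalities of orders, $A'$ is normal in a defect group $P'$ of $B'$. As in Section
\ref{proofmain}, $P'$ is a Sylow $p$-subgroup of an extension of $W'$ by $A'$. This
extension splits, because a central element of $W'$ inverts $A'$. Hence $P'\cong P$, and
Theorem \ref{classical} is proved.

\end{document}
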